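# Colourings and independent sets with logarithmic dependence on the clique number

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every graph with maximum degree Δ and clique number ω has chromatic number O(Δ log(ω log Δ)/log Δ). This is tight up to a constant factor whenever ω ≥ (log Δ)^ε, for any fixed ε > 0. Earlier bounds, even for the independence number, either depended linearly on ω or gained only the square root of the correct factor. As a consequence, the Lovász theta function has integrality gap O(Δ(log log Δ/log Δ)²).

## 1. Introduction

How much can the greedy bounds χ ≤ Δ+1 and α ≥ n/(Δ+1) be improved for an n-vertex graph with maximum degree Δ and clique number ω? The best known improvement factors, up to absolute constants, are as follows. Logarithms are natural.

| Factor gained | Independence number | Colouring |
|---|---|---|
| log Δ/(ω log log Δ) | Shearer [16] | Johansson [12], Molloy [14] |
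| (log Δ)/ω | Kang, refining OpenAI's 2026 proof of the conjecture of Ajtai, Erdős, Komlós and Szemerédi [1]; see [8] | fractional colouring: Davies, Dhawan, Methuku, Nguyen and Seo [8] |
| √(log Δ/log ω) | Bansal, Gupta and Guruganesh [5] | Bonamy, Kelly, Nelson and Postle [6] |

The first two rows give nothing once ω ≥ log Δ. Bansal, Gupta and Guruganesh [5] suggested that the right factor is log Δ/log ω and posed the problem of closing the gap. Alon [2] obtained this factor under the much stronger assumption that every neighbourhood is (ω−1)-colourable.

**Theorem 1.** There is an absolute constant C such that, for all Δ ≥ 3 and ω ≥ 2, every graph G with maximum degree at most Δ and clique number at most ω satisfies
$$\chi(G)\le C\,\frac{\Delta\,\log(\omega\log\Delta)}{\log\Delta}.$$

If G has average degree at most d, then at least half of its vertices have degree at most 2d. So for d ≥ 3 we also get
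$$\alpha(G)=\Omega\!\left(\frac{n\log d}{d\,\log(\omega\log d)}\right).$$

Ramsey graphs show that the factor log Δ/log ω cannot be exceeded when ω ≥ log Δ [5]. The next theorem extends this to every ω.

**Theorem 2.** For all integers Δ ≥ 3 and 2 ≤ ω ≤ Δ there is a graph G with maximum degree at most Δ in which every neighbourhood is (ω−1)-colourable, and
$$\alpha(G)\le 100\,|V(G)|\,\frac{\log\Delta}{\Delta\log\omega}.$$

These graphs have clique number at most ω. The two theorems have the following consequences.

* For fixed ε > 0 and (log Δ)^ε ≤ ω ≤ Δ, the largest possible values of χ and of n/α are both **Θ(Δ log ω/log Δ)**. This settles the problem of [5] in that range.
* For large Δ, the condition ω ≤ Δ^{1/f(c)} forces χ ≤ Δ/c with f(c) = O(c). Bonamy, Kelly, Nelson and Postle [6] showed that the best f lies between linear and quadratic and asked for its value. They worked with list colouring, and we determine the order of f for ordinary colouring.
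* For K_r-free graphs, the constants in the conjectures of [1] and [3] must lose a factor Ω(log r).

We give two applications. The first improves the bound O(Δ(log log Δ/log Δ)^{3/2}) of [5]. Up to log log factors it matches the Unique Games hardness Ω(Δ/log²Δ) of [4].

**Corollary 3.** Every graph with maximum degree at most Δ, where Δ ≥ 3, satisfies
$$\vartheta(G)\le O\!\left(\Delta\Big(\frac{\log\log\Delta}{\log\Delta}\Big)^2\right)\alpha(G).$$

Following Dhawan [9], call G *(k,r)-locally-sparse* if every neighbourhood contains at most k copies of K_r. For k = Δ^{εr} and r = O(log log Δ/log log log Δ), he proved χ = O((ε + r log log Δ/log Δ)Δ), and he asked for an extension to larger r. For ordinary colouring we obtain a stronger bound, with no restriction on r.

**Corollary 4.** Let Δ ≥ 3, r ≥ 2 and 1 ≤ k < Δ^r. Every (k,r)-locally-sparse graph with maximum degree at most Δ satisfies
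$$\chi(G)=O\!\left(\frac{\Delta\log(r\log\Delta)}{\log(\Delta k^{-1/r})}\right),$$
with an absolute implied constant.

**What remains open.** For ω = (log Δ)^{o(1)}, Theorems 1 and 2 differ by a factor of at most O(log log Δ). For ω = o(log log Δ), Kang's independence bound is better than ours. We do not prove a list-colouring version.

**Method.** We first build a random set of high entropy that is not independent. Each of its edges lies in a *cell*, which is a union of neighbourhoods of auxiliary marker vertices, and cells contain few points of the set. This stage does not use the clique number.

We then remove the edges one at a time. The two ends of an edge are replaced by a non-adjacent pair with the same conditional marginals. By an entropic form of Turán's theorem, this costs log ω in entropy. Forgetting which pair was replaced costs only O(log log Δ), because the pair lies in a cell. Enough entropy survives to force the final independent set to be large.

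Both stages are local. A fixed-point argument then gives a random independent set with finite-range dependence that contains every vertex with good probability, and the local lemma gives the colouring.

The weight process in the first stage is in the style of Johansson [12] and Martinsson and Steiner [13]. The replacement step is related to Zykov symmetrisation and to the exchange argument of Erdős and Szemerédi [10] for dense graphs. Entropic forms of Turán's theorem appear in Chao and Yu [7]. Local sampling rules are also used for colouring in [17].

## 2. Tools

### 2.1 Entropy

We write H for Shannon entropy, and f(S) = Σ_{v∈S} f(v) for a function f on vertices. The geometric distribution maximises entropy on the nonnegative integers for a given mean. By concavity, if X₁,…,X_m are nonnegative integer random variables with Σ𝔼X_i ≤ s, then
$$\sum_i H(X_i)\le s+s\log(1+m/s).\tag{1}$$

We write u ≁ v if uv is not an edge. In particular u ≁ u.

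**Lemma 5.** Let ν be a probability distribution on the vertices of a graph with clique number at most ω. There is a distribution π on ordered pairs (u,v) with u ≁ v such that both marginals equal ν and
$$H(\pi)\ge 2H(\nu)-\log\omega.$$

*Proof.* Restrict to the support of ν. Maximise Σν(u) log a(u) over positive vectors a with Σ_{u≁v} a(u)a(v) = 1, where the sum is over ordered pairs. The constraint forces a ≤ 1, and the objective tends to −∞ as any coordinate tends to 0. So a maximiser exists.

Lagrange multipliers give ν(u) = μ a(u) Σ_{v≁u} a(v), and summing over u gives μ = 1. Hence π(u,v) = a(u)a(v)1[u≁v] has both marginals equal to ν.

The Motzkin–Straus theorem [15] states that Σ_{u∼v} a(u)a(v) ≤ (1−1/ω)(Σ_u a(u))². Therefore (Σ_u a(u))² ≤ ω. By Jensen's inequality,
$$H(\pi)=2H(\nu)-2\sum_u\nu(u)\log\frac{a(u)}{\nu(u)}\ge 2H(\nu)-2\log\sum_u a(u)\ge 2H(\nu)-\log\omega.\qquad∎$$

Let π(ν) be the coupling of maximum entropy among those supported on non-adjacent pairs with both marginals ν. It is unique by strict concavity, and it depends only on ν and the graph induced on the support of ν.

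### 2.2 Local rules

Give the vertices of a graph independent uniform labels in [0,1]. Each label supplies countably many independent random numbers. A *local rule of radius ρ* assigns to each vertex v an output that is a fixed measurable function of the isomorphism type of the rooted, labelled ball of radius ρ around v. The law of the output is invariant under automorphisms of the graph. Our rules depend on the parameters d and ω, but not on the number of vertices.

**Theorem 6.** Let d be a sufficiently large integer, let ω ≥ 2, and suppose that
$$L:=\frac{\log d}{2000\log(\omega\log d)}\ge1.$$
There is a local rule of radius at most d²³ with the following property. On every n-vertex graph with maximum degree at most d and clique number at most ω, it outputs an independent set of expected size at least Ln/(20d).

Sections 3 and 4 prove this theorem. Fix such a graph G = (V,E), and put
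$$\lambda=\log d,\qquad p=L/d,\qquad W=pn,\qquad \delta=d^{-21}/4.$$
Asymptotic notation refers to d → ∞, uniformly in G and ω. Note that L = o(λ) and n/W ≤ d.

Both stages run in rounds. In each round we choose a fresh random *schedule*. Every vertex volunteers with probability d^{−21}. A volunteer with no other volunteer within distance 20 is then scheduled, with a probability chosen so that its overall probability of being scheduled is exactly δ. This is possible because a ball of radius 20 has at most d²¹ vertices. Scheduled vertices are at pairwise distance greater than 20.

## 3. First stage: covering the edges by cells

Given a set Z ⊆ V of *markers*, define the *cell* of y ∈ Z by
$$C_y=\bigcup_{z\in Z\cap N[y]}N(z).$$
Cells are counted according to their index y. An edge is *covered* if both its ends lie in one cell. Enlarging Z keeps covered edges covered.

**Proposition 7.** There are random sets Z and I₀, given by a local rule of radius O(λ/δ), and a finite-valued random variable Y that determines Z, such that:

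1. Every edge of G[I₀] is covered, and every vertex of I₀ lies in at most 2λ¹⁰ cells.
2. We have 𝔼|Z| ≤ W, 𝔼|I₀| ≤ W, 𝔼e(G[I₀]) ≤ 2LW and 𝔼Σ_{y∈Z}|I₀∩C_y|² ≤ λ¹⁵W.
3. H(I₀ | Y) ≥ (7/30 − o(1))Wλ.

### 3.1 The process

Each vertex v is *live* or *finished* and has a weight x(v). We maintain disjoint sets I and Z of finished vertices. A finished vertex has weight 1 if it lies in I∪Z, and weight 0 otherwise. Initially all vertices are live with weight p.

The *load* of v is ℓ(v) = x(N(v)). An edge is *open* if both its ends are live and it is not covered. Let U(v) be the set of vertices joined to v by an open edge. At the start of each round, every live vertex will satisfy
$$p\le x(v)\le d^{-9/10},\qquad \ell(v)\le\lambda^2.\tag{2}$$

In a round, each scheduled live vertex v makes a *step*, which finishes it. With a = x(v), there are three outcomes:

* With probability a/3, v joins I, and all vertices of U(v) are finished with weight 0.
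* With probability 2a/3, v joins Z.
* With probability 1−a, v gets weight 0.

In the last two cases, the weights on U(v) are multiplied by 1/(1−a/3). Here U(v) is evaluated before the step.

After the steps, all live vertices violating (2) are *discarded*, meaning that they are finished with weight 0. This restores (2). We run ⌈λ/δ⌉ rounds and then finish all remaining live vertices with weight 0.

Every edge inside I is covered. Indeed, when its first end joined I, the other end was live and survived, so the edge was not open.

### 3.2 Drift estimates

Let x′ be the weights after one step at v, and let a = x(v). For all u,w ∈ V,
$$\mathbb E x'(u)=x(u),\qquad 
\mathbb E\,x'(u)x'(w)\le x(u)x(w)\big(1+a\,1[u,w\in U(v)]\big)+a\,1[u=w=v].\tag{3}$$
For u,w ∈ U(v), the product is multiplied in expectation by 1/(1−a/3) ≤ 1+a. For u = v and w ∈ U(v), its expectation is (2a/3)x(w)/(1−a/3) ≤ a x(w). The other cases are immediate.

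We track five nonnegative quantities:
$$X=\sum_{u\text{ live}}x(u),\qquad F=\sum_{uw\text{ open}}x(u)x(w),\qquad M=\sum_{uw\in E}x(u)x(w),$$
$$K=\sum_{u\text{ live}}x(u)\log\frac{x(u)}p,\qquad Q=\sum_{z\in Z}\ell(z)^2 .$$
For such a quantity Ψ, let ∂Ψ be the sum, over live v, of the expected change in Ψ caused by a step at v.

Each summand above is indexed by a vertex or an edge and depends only on the state within distance 2 of it. A step at v changes the state only in N[v]. So each summand is affected by at most one step per round, and the steps of a round change Ψ by δ∂Ψ in conditional expectation. Discarding increases none of the five quantities.

For live y, let 𝒟(y) be the set of open edges that contain y or would become covered if y were added to Z. Put
$$R=\sum_{y\text{ live}}x(y)\sum_{uw\in\mathcal D(y)}x(u)x(w).$$
The next lemma shows that R both bounds the growth of M and Q and forces F to decrease.

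**Lemma 8.** We have
$$\partial X=-X,\quad \partial F\le-\max\{2F,\,R/3\},\quad \partial M\le R,\quad \partial K\le F,\quad \partial Q\le2\lambda^2R+3\lambda^4X.$$

*Proof.* The identity for X follows from (3), since the stepping vertex ceases to be live.

For F, consider a step at y with a = x(y). No edge becomes open, and the open edges containing y lose their whole contribution. An open edge outside 𝒟(y) has at most one end in U(y), so its expected contribution does not increase.

Now take an edge of 𝒟(y) not containing y. If neither end is in U(y), its contribution is multiplied in expectation by at most 1−2a/3. Otherwise it stays open only in the third outcome, and the factor is at most
$$\frac{1-a}{(1-a/3)^2}\le1-\frac a3.$$
Summing over y gives both ∂F ≤ −2F and ∂F ≤ −R/3.

Write u ≈ y if u and y are equal, are adjacent, or have a common neighbour in Z. If u,y ∈ U(v) and u ≈ y, then uv ∈ 𝒟(y), by the definition of a cell. Hence
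$$\sum_{v\text{ live}}x(v)\sum_{\substack{(u,y)\in U(v)^2\\ u\approx y}}x(u)x(y)\le 2R.\tag{4}$$
Together with (3), this gives ∂M ≤ R.

A step at v removes the nonnegative term of v from K. It increases the term of each u ∈ U(v) in expectation by x(u) log(1/(1−x(v)/3)) ≤ x(u)x(v)/2. So ∂K ≤ F.

Finally, by (3), a step at v increases ℓ(z)² in expectation by at most
$$x(v)\,1[v\in N(z)]+x(v)\,x\big(U(v)\cap N(z)\big)^2.$$
By (2), a live vertex has at most λ² neighbours in Z. Summing over v and the existing markers z, and using (4), gives at most λ²X + 2λ²R. If v becomes a marker, its new load is at most 3λ²/2. So new markers contribute at most (3/2)λ⁴X. ∎

### 3.3 Proof of Proposition 7

Initially X = W, F = M ≤ LW/2 and K = Q = 0. Let a subscript t denote the value at the start of round t. The estimates for X and F give
$$\delta\sum_t\mathbb EX_t\le W,\qquad \delta\sum_t\mathbb EF_t\le \frac{LW}4,\qquad \delta\sum_t\mathbb ER_t\le\frac{3LW}2 .$$
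Consequently, at the end of the process,
$$\mathbb EM\le 2LW,\qquad \mathbb EQ\le3\lambda^2LW+3\lambda^4W\le4\lambda^4W.\tag{5}$$
Moreover, the total expected decrease caused by discarding is at most 2LW for M, and at most LW/4 for K.

**Little weight is lost.** A discarded vertex with x(v) > d^{−9/10} removes at least x(v)λ/20 from K. So these vertices have expected total weight at most 5LW/λ = o(W).

Discarding a set S of vertices with load above λ² lowers M by at least λ²x(S)/2. So these vertices have expected total weight at most 4LW/λ² = o(W).

After the last round, the expected live weight is at most (1−δ)^{λ/δ}W ≤ W/d. Steps preserve total weight in expectation, so
$$(1-o(1))W\le\mathbb E|I\cup Z|\le W,\qquad \mathbb E|Z|=\tfrac23\,\mathbb E|I\cup Z|.$$

**Entropy.** Let σ be the list of all schedules in this stage, and put Y = (σ,Z). Each vertex steps at most once. So, given σ, the pair (I,Z) and the sequence of step outcomes determine each other. Given the past, a step with weight a has entropy at least a log(1/a) ≥ 0.9λa. The chain rule gives
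$$H(I,Z\mid\sigma)\ge0.9\,\lambda\,\mathbb E|I\cup Z|=(0.9-o(1))W\lambda.$$
By (1), H(Z) ≤ (2/3+o(1))Wλ. Hence H(I | Y) ≥ (7/30−o(1))Wλ.

**Pruning.** At the end, ℓ(v) = |N(v)∩(I∪Z)|. Obtain I₀ from I by deleting every vertex that has load above λ⁵ or is adjacent to a marker with load above λ⁵.

At most (2M+Q)/λ⁵ vertices are deleted. By (5), this has expectation at most 5W/λ. By (1), H(I∖I₀) = O(W), which proves assertion 3.

A vertex u ∈ I₀ lies in at most Σ_{z∈Z∩N(u)}|Z∩N[z]| ≤ λ⁵(λ⁵+1) cells. This proves assertion 1.

Every marker has at most λ⁵ neighbours in I₀, so |I₀∩C_y| ≤ λ⁵(1+ℓ(y)). Therefore Σ_y|I₀∩C_y|² ≤ 2λ¹⁰(|Z|+Q). Also e(G[I₀]) ≤ M. Assertion 2 now follows from (5).

Each round, and the pruning, increases the radius of the rule by an absolute constant. ∎

## 4. Second stage: removing the edges

From now on Y and Z do not change. A *configuration* is a function ξ: V → {0,1,2,…}, viewed as a multiset of particles. Define
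$$e(\xi)=\sum_{uv\in E}\xi(u)\xi(v),\qquad S(\xi)=\sum_{y\in Z}\xi(C_y)^2,\qquad \Lambda=\lambda^{16}.$$
Call ξ *admissible* if every edge inside its support is covered and every vertex of its support lies in at most 2λ¹⁰ cells. The indicator of I₀ is admissible.

### 4.1 One move

Let ξ be a random admissible configuration, jointly distributed with Y, and fix y ∈ V. Let ℰ be the event that y ∈ Z and that C_y ∩ supp ξ spans an edge. Put b_y = ℙ(ℰ).

The *move at y* does nothing outside ℰ. On ℰ it proceeds as follows.

1. Choose (u,v) uniformly among the ordered adjacent pairs in C_y ∩ supp ξ. Put J = ξ − 1_u − 1_v.
2. Let Φ be the restriction of (Z,J) to the ball of radius 6 around y. Let ν_Φ be the conditional law of u given ℰ and Φ. By symmetry it is also the conditional law of v.
3. Using fresh randomness, sample (u′,v′) from π(ν_Φ). Put ξ′ = J + 1_{u′} + 1_{v′}.

Conditionally on ℰ, the four pairs
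$$(\Phi,u),\ (\Phi,v),\ (\Phi,u'),\ (\Phi,v')\quad\text{have the same law.}\tag{6}$$

**Lemma 9.** Suppose that ξ(C_y) ≤ Λ whenever y ∈ Z. Then ξ′ is almost surely admissible, ξ′(V) = ξ(V), and
$$\mathbb Ee(\xi')=\mathbb Ee(\xi)-b_y,\qquad \mathbb ES(\xi')\le\mathbb ES(\xi)+4\lambda^{10}b_y .$$
Moreover, for every 0 < ε ≤ 1,
$$H(\xi'\mid Y)\ge H(\xi\mid Y)-b_y\log(\omega/\varepsilon)-\varepsilon\Lambda^2\,\mathbb P(y\in Z).$$

*Proof.* The vertex u is within distance 2 of y. So (Φ,u) determines the cells containing u and the restriction of J to those cells and to N(u).

Almost surely u lies in C_y, u lies in at most 2λ¹⁰ cells, and every edge from u to supp J is covered. By (6), the same holds for u′ and v′. Since u′ ≁ v′, the configuration ξ′ is admissible. Also ξ′(C_y) = ξ(C_y).

For any vertices s and t, possibly equal,
$$e(J+1_s+1_t)=e(J)+J(N(s))+J(N(t))+1[s\sim t],$$
$$S(J+1_s+1_t)=S(J)+g(s)+g(t)+2k(s,t).$$
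Here g(s) is the sum of 2J(C)+1 over the cells C containing s, and k(s,t) is the number of cells containing both s and t. By (6), the terms involving only one of the two vertices have the same expectation before and after the move. Since u ∼ v, u′ ≁ v′ and k(u′,v′) ≤ 2λ¹⁰, the claims about e and S follow.

For the entropy bound, let A = (u,v) and A′ = (u′,v′) on ℰ. Outside ℰ put A = A′ = ∗ and J = ξ. Let h = 𝔼[H(ν_Φ) | ℰ]. The configuration ξ is a function of (J,A), and Φ is a function of (J,Y). Therefore
$$H(\xi\mid Y)\le H(J,A\mid Y)\le H(J,1_{\mathcal E}\mid Y)+2b_yh.$$
Given ℰ, J and Y, the pair A′ has law π(ν_Φ). By Lemma 5,
$$H(\xi',A'\mid Y)=H(J,A'\mid Y)\ge H(J,1_{\mathcal E}\mid Y)+b_y(2h-\log\omega).$$
Combining the two inequalities,
$$H(\xi'\mid Y)\ge H(\xi\mid Y)-b_y\log\omega-H(A'\mid\xi',Y).$$

Condition on (ξ′,Y). If y ∉ Z, then A′ = ∗. Otherwise A′ is either ∗ or one of at most Λ² ordered pairs from C_y ∩ supp ξ′. Compare its law with the distribution that gives relative weight 1 to ∗ and ε to each such pair. Nonnegativity of relative entropy gives
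$$H(A'\mid\xi',Y)\le b_y\log(1/\varepsilon)+\mathbb P(y\in Z)\log(1+\varepsilon\Lambda^2).$$
The lemma follows. ∎

### 4.2 Proof of Theorem 6

To *clean* a configuration, delete all particles lying in cells C_y with ξ(C_y) > Λ. Cleaning preserves admissibility and does not increase e. If it deletes k particles, it lowers S by at least Λk.

Start with the indicator of I₀ and clean it. Then run T = ⌈Λ²λ/δ⌉ rounds. In each round, make the move at every scheduled vertex and then clean. The laws ν_Φ are computed from the distribution of (Z,ξ) at the start of the round.

At the end, output the vertices of supp ξ that have no neighbour in supp ξ. This is an independent set.

**Locality.** Suppose that the state of each vertex at the start of a round is given by a local rule of radius ρ. The joint law of the states within distance 6 of y is then determined by the unlabelled ball of radius ρ+6 around y. So are the distributions ν_Φ and π(ν_Φ).

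The random choices in a move can be made invariantly under isomorphisms, by ordering nearby vertices with fresh labels and using a fresh label at y. Thus each round increases the radius by an absolute constant. The two stages have at most d²² rounds in total, so the final radius is at most d²³.

**Applying Lemma 9 to a round.** The schedule of a round is independent of the current (Y,ξ). Condition on the schedule, and perform its moves one after another. A move changes ξ only within distance 2 of its centre and reads the state only within distance 6. So earlier moves in the round do not alter b_y, ν_Φ or ξ(C_y) for later ones, and Lemma 9 applies to each move.

Now average over the schedule. Removing the conditioning on the schedule can only increase the entropy of the resulting configuration. Hence the estimates of Lemma 9 hold for the moves of a whole round, with b_y replaced by m_t := δΣ_y b_y and ℙ(y∈Z) replaced by δ𝔼|Z|.

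**Edges.** Round t lowers 𝔼e(ξ) by at least m_t. Therefore
$$\sum_t m_t\le2LW.\tag{7}$$
At the start of a round, every edge in the support lies in a cell, and every cell has at most Λ particles. So 𝔼e(ξ) ≤ Λ²Σ_y b_y, and each round multiplies 𝔼e(ξ) by at most 1−δ/Λ². At the end,
$$\mathbb Ee(\xi)\le2LW/d=o(W).\tag{8}$$

**Entropy lost in cleaning.** By Proposition 7, Lemma 9 and (7), the expected total number of deleted particles is at most
$$\frac{\lambda^{15}W+8\lambda^{10}LW}{\Lambda}\le\frac{2W}{\lambda}.$$
Each cleaning lowers H(ξ | Y) by at most the entropy of the deleted configuration. Apply (1) to the n(T+1) variables that count the deletions at each vertex in each cleaning. Since log T = O(λ), the total loss is O(W).

**Entropy lost in moves.** Take ε = λ^{−65}. We have Λ²δT ≤ 2λ⁶⁵. By (7), the total loss is at most
$$2LW\log(\omega\lambda^{65})+2W\le130\,LW\log(\omega\lambda)+2W=(0.065+o(1))W\lambda .$$
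Since 7/30 − 0.065 > 0.16, the final configuration satisfies
$$H(\xi)\ge H(\xi\mid Y)\ge0.15\,W\lambda.\tag{9}$$

**The support is large.** The numbers 2^{−ξ(V)} sum to 1 over all configurations with a given support. Hence H(ξ | supp ξ) ≤ (log 2)𝔼ξ(V) ≤ W.

If 𝔼|supp ξ| ≤ W/10, then (1) would give H(ξ) ≤ (0.1+o(1))Wλ, contradicting (9). So 𝔼|supp ξ| > W/10. By (8), the output has expected size at least W/10 − 2𝔼e(ξ) ≥ W/20. ∎

## 5. From the local rule to a colouring

Theorem 6 controls only the average probability that a vertex is chosen. We now obtain a bound for every vertex while keeping the dependence local. The fixed-point step is the one used to prove the existence of market equilibria.

**Lemma 10.** Let D be an integer such that d = 4D and ω satisfy the hypotheses of Theorem 6, and put γ = L/(20d). Let G have maximum degree at most D and clique number at most ω. There are independent random seeds, one for each vertex, and a random independent set I such that for every v:

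* ℙ(v ∈ I) ≥ γ/8;
* the event v ∈ I depends only on the seeds within distance d²³+1 of v.

*Proof.* Let V = V(G) and n = |V|. Fix an integer B with 2^B > 8n/γ.

For h: V → {0,…,B}, define a graph G_h. Its vertices are the pairs (v,s), where s is a binary string of length h(v). Join (u,s) to (v,s′) if uv ∈ E(G) and one of s, s′ is a prefix of the other.

Projection to G is a homomorphism, so G_h has clique number at most ω. Also
$$e(G_h)=\sum_{uv\in E(G)}2^{\max\{h(u),h(v)\}}\le D\sum_v2^{h(v)}=D\,|V(G_h)|.$$
So at least half of the vertices of G_h have degree at most 4D. Apply the rule of Theorem 6 to the subgraph that they induce, and let A_h be its output. The set
$$I_h=\{v:(v,0^{h(v)})\in A_h\}$$
is independent in G.

Fix a binary string of length B. Adding its initial segments modulo 2 to all strings gives an automorphism of G_h. These automorphisms act transitively on the copies of each v. Therefore
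$$\sum_v2^{h(v)}\,\mathbb P(v\in I_h)=\mathbb E|A_h|\ge\frac\gamma2\sum_v2^{h(v)}.$$

For t ∈ [0,B]^V, choose h by rounding the coordinates of t up or down independently, so that 𝔼h(v) = t(v). Let f_v(t) be the resulting probability that v ∈ I_h. This is a continuous function of t. Since 2^{t(v)} ≥ 2^{h(v)}/2 and 𝔼2^{h(v)} ≥ 2^{t(v)}, we have
$$\sum_v2^{t(v)}f_v(t)\ge\frac\gamma4\sum_v2^{t(v)}.\tag{10}$$

Consider the map that sends each coordinate t(v) to the point of [0,B] nearest to t(v) + γ/8 − f_v(t). By Brouwer's theorem it has a fixed point t. At this point, t(v) > 0 implies f_v(t) ≤ γ/8, and t(v) < B implies f_v(t) ≥ γ/8.

By the first implication, the left side of (10) is at most n + (γ/8)Σ_v 2^{t(v)}. So Σ_v 2^{t(v)} ≤ 8n/γ < 2^B. Thus t(v) < B for every v, and the second implication gives f_v(t) ≥ γ/8 for every v.

Take I = I_h for this t. The seed at v consists of h(v) and independent labels for all possible copies of v. Projection to G does not increase distances, and the degree of (u,s) in G_h is determined by h on N[u]. This gives the stated range of dependence. ∎

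We use the symmetric Lovász Local Lemma. If each bad event has probability at most q and is mutually independent of all but at most b of the others, and eq(b+1) ≤ 1, then with positive probability no bad event occurs.

**Lemma 11.** Let Δ be sufficiently large. In every graph with maximum degree at most Δ and clique number at most ω, one can remove O(Δ log(ω log Δ)/log Δ) independent sets so that the remaining graph has maximum degree at most Δ/2.

*Proof.* Put D = ⌊Δ^{1/50}⌋ and d = 4D, and define L and γ as before. Then L = Ω(log Δ/log(ω log Δ)). If L < 1, a greedy colouring suffices. So assume L ≥ 1.

Partition the vertices uniformly at random into k = ⌈2Δ/D⌉ parts. By Chernoff's bound, the probability that a given vertex has more than D neighbours in some part is at most ke^{−D/6}. Each such event depends on at most Δ² others. By the local lemma, we can fix a partition in which every vertex has at most D neighbours in each part.

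In each part take ⌈16/γ⌉ copies of the random independent set from Lemma 10, with all copies in all parts independent. Remove these k⌈16/γ⌉ = O(Δ/L) sets. Each vertex remains with probability at most e^{−2} < 1/4.

The number of remaining neighbours of a vertex v is a sum of k independent variables with values in [0,D], and its mean is at most Δ/4. By Hoeffding's inequality, it exceeds Δ/2 with probability at most
$$\exp\!\left(-\frac{2(\Delta/4)^2}{kD^2}\right)\le\exp\!\left(-\frac{\Delta^{49/50}}{24}\right).$$
This event depends only on seeds within distance d²³+2 ≤ √Δ of v. So it is mutually independent of all but at most Δ^{2√Δ+1} of the other such events. The local lemma completes the proof. ∎

**Proof of Theorem 1.** For bounded Δ, use the greedy bound. Otherwise apply Lemma 11 with the degree bounds Δ_j = Δ/2^j for as long as Δ_j ≥ √Δ. Since log Δ_j ≥ (log Δ)/2, the j-th application uses O(2^{−j}Δ log(ω log Δ)/log Δ) colours. Colour the remaining graph greedily with at most √Δ+1 colours, and sum. ∎

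## 6. Proof of Theorem 2

Put m = ⌈4 log Δ/log ω⌉, so that m ≤ 5 log Δ/log ω. Let n be large and put B = ⌈4mn/Δ⌉.

For each v ∈ [n] and i ∈ [m], choose b_i(v) ∈ [B] and c_i(v) ∈ [ω] independently and uniformly. Say that u and v *agree at i* if b_i(u) = b_i(v). Join u and v if, for some i, they agree at i and c_i(u) ≠ c_i(v).

A given set of 2B vertices is independent only if, for every i, the function c_i is constant on each of its at most B classes under b_i. This has probability at most ω^{−mB}. So the expected number of independent sets of size 2B is at most
$$\left(\frac{en}{2B}\right)^{2B}\omega^{-mB}\le\Delta^{2B}\Delta^{-4B},$$
which tends to 0 as n → ∞.

Delete the following vertices:

* those of degree greater than Δ;
* those in a pair that agrees at two different indices;
* those in a triple whose three pairs agree at three distinct indices.

Each vertex has expected degree at most mn/B ≤ Δ/4, so the first kind has expected number at most n/4. The expected numbers of offending pairs and triples are at most (mn/B)² and (mn/B)³, which are bounded independently of n.

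By Markov's inequality, some outcome leaves a graph G with at least n/2 vertices and
$$\alpha(G)<2B\le\frac{10mn}{\Delta}\le100\,|V(G)|\frac{\log\Delta}{\Delta\log\omega}.$$

In G, the ends of each edge agree at exactly one index. The three edges of a triangle cannot have three distinct indices, and if two of them have the same index, then so does the third.

Hence all vertices in one component of G[N(v)] agree with v, and with each other, at a single index i. The function c_i colours this component properly and avoids the colour c_i(v). So G[N(v)] is (ω−1)-colourable. ∎

## 7. Proofs of the corollaries

**Proof of Corollary 3.** We follow the reduction in [5], and may assume that Δ is large. The number ϑ(G) is the maximum of Σ_v‖z_v‖² over vectors satisfying ‖z₀‖ = 1, z₀·z_v = ‖z_v‖², and z_u·z_v = 0 for every edge uv.

Take an optimal solution and put x_v = ‖z_v‖². By Bessel's inequality, the values x_v sum to at most 1 on every clique.

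We use a theorem of Halperin [11], as stated in [5, §2]: for 0 ≤ η ≤ 1/2,
$$\alpha(G)=\Omega\!\left(\frac{\Delta^{2\eta}}{\Delta\sqrt{\log\Delta}}\,\big|\{v:x_v\ge\eta\}\big|\right).$$
Take η = 2 log log Δ/log Δ, and split the vertices into three classes.

* Vertices with x_v ≤ 1/log²Δ contribute at most n/log²Δ ≤ (Δ+1)α(G)/log²Δ.
* Vertices with x_v ≥ η contribute O(Δα(G)/log^{7/2}Δ), by Halperin's theorem.
* The remaining vertices induce a graph with clique number at most log²Δ. By Theorem 1 there are O(ηΔ)α(G) of them, so they contribute O(η²Δ)α(G).

Adding the three contributions gives the result. ∎

**Proof of Corollary 4.** Put D = Δk^{−1/r}. We may assume that Δ is large and D ≥ log²Δ, since otherwise the greedy bound suffices.

Partition the vertices uniformly at random into q = ⌈ek^{1/r}⌉ parts, so that Δ/q ≥ D/4. By Chernoff's bound, a vertex v has more than 2Δ/q neighbours in its own part with probability at most Δ^{−3}.

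Let j = ⌈3 log Δ⌉. The probability that N(v) contains j disjoint copies of K_r, all in the part of v, is at most (kq^{−r})^j ≤ Δ^{−3}.

By the local lemma, there is a partition in which neither event occurs at any vertex. Every part then has maximum degree at most 2Δ/q and clique number at most rj. Applying Theorem 1 to each part gives
$$\chi(G)\le q\cdot C\,\frac{2\Delta}{q}\cdot\frac{\log(rj\log\Delta)}{\log(D/2)}=O\!\left(\frac{\Delta\log(r\log\Delta)}{\log D}\right).\qquad∎$$

## References

1. M. Ajtai, P. Erdős, J. Komlós, E. Szemerédi, On Turán's theorem for sparse graphs, *Combinatorica* 1 (1981).
2. N. Alon, Independence numbers of locally sparse graphs and a Ramsey type problem, *Random Structures Algorithms* 9 (1996).
3. N. Alon, M. Krivelevich, B. Sudakov, Coloring graphs with sparse neighborhoods, *J. Combin. Theory Ser. B* 77 (1999).
4. P. Austrin, S. Khot, M. Safra, Inapproximability of vertex cover and independent set in bounded degree graphs, *Theory of Computing* 7 (2011).
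5. N. Bansal, A. Gupta, G. Guruganesh, On the Lovász theta function for independent sets in sparse graphs, *SIAM J. Comput.* 47 (2018); arXiv:1504.04767.
6. M. Bonamy, T. Kelly, P. Nelson, L. Postle, Bounding χ by a fraction of Δ for graphs without large cliques, *J. Combin. Theory Ser. B* 157 (2022); arXiv:1803.01051.
7. T.-W. Chao, H.-H. H. Yu, When entropy meets Turán: new proofs and a hypergraph Turán theorem, preprint (2024).
8. E. Davies, A. Dhawan, A. Methuku, H. Nguyen, J. Seo, Fractional colorings of K_r-free graphs with local demands, arXiv:2611.04297. The results of OpenAI and Kang are quoted from this paper.
9. A. Dhawan, Bounds for the independence and chromatic numbers of locally sparse graphs, arXiv preprint (2024).
10. P. Erdős, E. Szemerédi, On a Ramsey type theorem, *Period. Math. Hungar.* 2 (1972).
11. E. Halperin, Improved approximation algorithms for the vertex cover problem in graphs and hypergraphs, *SIAM J. Comput.* 31 (2002).
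12. A. Johansson, The choice number of sparse graphs, manuscript (1996).
13. A. Martinsson, R. Steiner, Random independent sets in triangle-free graphs, *Forum Math. Sigma* 13 (2025).
14. M. Molloy, The list chromatic number of graphs with small clique number, *J. Combin. Theory Ser. B* 134 (2019).
15. T. S. Motzkin, E. G. Straus, Maxima for graphs and a new proof of a theorem of Turán, *Canad. J. Math.* 17 (1965).
16. J. B. Shearer, On the independence number of sparse graphs, *Random Structures Algorithms* 7 (1995).
17. Colouring graphs with a forbidden three-colourable subgraph, arXiv:2612.13245.
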